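# The De Giorgi–Federer structure theorem on configuration and Wiener spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the structure theorem for sets of finite perimeter on the Poisson configuration space and on Wiener space, with densities defined by the heat semigroup. The perimeter of every Borel set equals the codimension-one measure of its essential boundary. When this measure is finite, the essential boundary is $C^1$-rectifiable, and the set blows up to a half-space at almost every boundary point. A main tool is a sharp, dimension-free Lusin–Lipschitz theorem for BV functions, valid under any Bakry–Émery curvature bound.

## 1. Introduction

We consider two probability spaces $(X,m)$. Each has tangent Hilbert spaces $H_x$ and a random perturbation $x_t$ of every point $x$.

**(P) Configuration space.** $X=\Upsilon$ is the space of counting measures $x=\sum_i\delta_{p_i}$ on $\mathbb R^n$ with $x(B_r)=O(r^n)$ as $r\to\infty$. It carries the vague topology and the Poisson measure $m=\pi$ with Lebesgue intensity. The space $H_x$ consists of the square-summable families of vectors in $\mathbb R^n$ indexed by the particles. We set
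$$x_t=\sum_i\delta_{p_i+\sqrt{2t}\,\xi_i},$$
where the $\xi_i$ are independent standard Gaussian vectors.

**(W) Wiener space.** $X$ is an infinite-dimensional separable Banach space with a nondegenerate centred Gaussian measure $m$, and $H_x=H$ is the Cameron–Martin space. We set
$$x_t=e^{-t}x+\sqrt{1-e^{-2t}}\,\xi,\qquad \xi\sim m.$$

In both cases $\langle\nu,\xi\rangle$ is a centred Gaussian variable of variance $|\nu|^2$ for $\nu\in H_x$. The heat semigroup $T_tf(x)=\mathbb Ef(x_t)$ is defined at every point.

The *density* of a Borel set $E$ at $x$ is $\lim_{t\downarrow0}T_t\chi_E(x)$, when this limit exists. The *essential boundary* $\partial_*E$ is the set of points where $E$ has neither density $0$ nor density $1$. It is a Suslin set, since $(t,x)\mapsto T_t\chi_E(x)$ is Borel.

We write $\operatorname{Per}(E)$, $\|E\|$ and $\nu_E$ for the perimeter, the perimeter measure and the inner unit normal. They are defined in [BS] for (P) and in [FH] for (W). We write $\rho$ for the codimension-one measure of Bruè–Suzuki [BS], respectively Feyel–de La Pradelle [FP].

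**Theorem A.** *In both settings, every Borel set $E\subset X$ satisfies*

**(a)** *(Federer's criterion)* $\operatorname{Per}(E)=\rho(\partial_*E)$ *in* $[0,\infty]$.

*If this quantity is finite, then the following also hold.*

**(b)** *(Representation)* $\|E\|=\rho\llcorner\partial_*E$.

**(c)** *(Rectifiability) Up to a $\rho$-null set, $\partial_*E$ is covered by countably many $C^1$ graphs. At $\rho$-a.e. point of $\partial_*E$, the vector $\nu_E$ is normal to one of these graphs through that point.*

**(d)** *(Blow-up) For $\rho$-a.e. $x\in\partial_*E$,*
$$\lim_{t\downarrow0}\ \mathbb E\,\big|\chi_E(x_t)-\mathbf 1_{\{\langle\nu_E(x),\xi\rangle>0\}}\big|=0.$$
*In particular, at $\rho$-a.e. point of $X$ the density of $E$ exists and equals $0$, $\frac12$ or $1$.*

Graphs are defined in §2. In (P), a $C^1$ graph expresses one coordinate of one particle as a function of all the other coordinates. This function is vaguely continuous. It is also Lipschitz and continuously Fréchet differentiable under $\ell^2$ displacements of the particles.

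For the second theorem, let $(\mathcal E,\mathcal D)$ be a symmetric, strongly local, conservative Dirichlet form on a $\sigma$-finite space $(M,m)$. Suppose it has a carré du champ $\Gamma$, and write $|\nabla f|^2=\Gamma(f,f)$ and $\mathcal E(f)=\int|\nabla f|^2dm$. Assume that, for some $\kappa\ge0$, its semigroup satisfies the Bakry–Émery bound
$$|\nabla T_tf|^2\le e^{2\kappa t}\,T_t|\nabla f|^2\qquad(f\in\mathcal D).\tag{1.1}$$
The total variation of $f\in L^2$ is
$$V(f)=\inf\Big\{\liminf_l\int|\nabla f_l|\,dm:\ f_l\in\mathcal D,\ f_l\to f\text{ in }L^2\Big\}.$$

**Theorem B.** *If $V(f)<\infty$ and $\lambda>0$, there is $g\in\mathcal D$ with $|\nabla g|\le\lambda$ and*
$$m(f\ne g)\le\frac{V(f)}{\lambda}+\frac{\kappa\|f\|_2^2}{4\lambda^2}.$$

The constant $1$ in front of $V(f)/\lambda$ is sharp, as $f=\chi_{[0,1]}$ on $\mathbb R$ shows. The theorem covers all $\mathrm{RCD}(K,\infty)$ spaces, where $g$ has a $\lambda$-Lipschitz representative. An $L^1$ version is given in §3.

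### Previous results

- Hino [Hi] in (W), and Bruè–Suzuki [BS] in (P), represented $\|E\|$ as the restriction of $\rho$ to a boundary assembled from finite-dimensional sections. That boundary depends on a basis or an exhaustion.
- Ambrosio–Miranda–Pallara [AMP] proved rectifiability in (W) by graphs of Sobolev functions, which need not be continuous. Lipschitz rectifiability was left open.
- Ambrosio–Figalli [AF] introduced semigroup densities in (W) and proved that $T_t\chi_E\to\frac12$ in $L^2(\|E\|)$. They represented $\|E\|$ using densities along a sequence $t_i$ that depends on $E$. They identified blow-up at almost every point as the main open problem.
- Ambrosio–Figalli–Runa [AFR] proved the convergence in (d) for (W) after integration in $x$ against $\|E\|$. This gives almost everywhere convergence along subsequences.
- Ambrosio–Bruè–Trevisan [ABT] proved Lusin–Lipschitz approximation for $W^{1,p}$, $p>1$, on Gaussian spaces, and for $W^{1,2}$ on $\mathrm{RCD}(K,\infty)$ spaces. Shaposhnikov [Sh] reached $|\nabla f|\in L\log L$ on Gaussian spaces.

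To my knowledge, all four parts of Theorem A are new in both settings. Theorem B supplies the missing $W^{1,1}$ and BV endpoint of [ABT, Sh].

### Method

We prove Theorem B by projecting $f$ orthogonally onto the $\lambda$-Lipschitz functions. The first step is the invariance argument of Brezis and Ouhabaz [Ou]. Replacing a covering argument by a variational problem is in the spirit of the work of Ouyang–Spector–Stockdale [OSS] on Riesz transforms.

In §4 we improve "Lipschitz" to "$C^1$". In §5 we combine this with the slicing idea of [AMP] to obtain (c) and (d) $\|E\|$-almost everywhere. In §6 a martingale argument shows that the rest of $\partial_*E$ is $\rho$-null. Section 7 proves the converse direction of (a).

## 2. Preliminaries

### Charts

Let $\mathcal S^{d-1}$ be spherical Hausdorff measure, normalized as usual. In (W), fix an orthonormal basis $(h_i)$ of $H$ whose coordinate functionals $\hat h_i$ lie in $X^*$.

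A *chart of level $j$* consists of a map $\Phi:\mathbb R^d\times Y\to X$, an open set $\Omega\subset\mathbb R^d$, a weight $w$ and a set $Y_0\subset Y$, as follows.

- In (W) there is one chart. We take $d=j$, $\Omega=\mathbb R^d$, $Y=Y_0=\bigcap_{i\le j}\ker\hat h_i$ with its Gaussian measure, and $\Phi(z,y)=y+\sum z_ih_i$. The weight $w$ is the standard Gaussian density.
- In (P) there is one chart for each $k\ge1$. We take $d=nk$, $Y=\Upsilon$ with measure $\pi$, $Y_0=\{y:y(B_j)=0\}$, and $\Phi(z,y)=y+\sum_{i\le k}\delta_{z_i}$. The set $\Omega$ consists of the $k$-tuples of distinct points of the open ball $B_j$, and $w=1/k!$.

We use $m$ for the reference measure on every auxiliary space. With $A_y=\{z:\Phi(z,y)\in A\}$, put
$$\rho_j(A)=\sum\int_{Y_0}\int_{A_y\cap\Omega}w\,d\mathcal S^{d-1}\,dm(y),\qquad
\|E\|_j(A)=\sum\int_{Y_0}\int_{A_y\cap\Omega}w\,d|D\chi_{E_y}|\,dm(y).$$
The sums run over the charts of level $j$. A section that does not have locally finite perimeter contributes infinite total mass.

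The measure $\rho$ is the increasing limit of the $\rho_j$. In (P), configurations that have multiple points or violate our growth condition are null for $\pi$ and for each $\rho_j$. Thus our setting agrees with that of [BS].

Let $\Pi_j$ be the orthogonal projection of $H_x$ onto $\operatorname{span}(h_1,\dots,h_j)$ in (W), and onto the particles in $B_j$ in (P). We use two known facts.

**(F1)** $\operatorname{Per}(E)=\sup_j\|E\|_j(X)$. If this is finite, then $\|E\|_j=|\Pi_j\nu_E|\,\|E\|$, which increases to $\|E\|$. Moreover, $\|E\|_j$-a.e., the inner normal of the section $E_y$ is $\Pi_j\nu_E/|\Pi_j\nu_E|$.

**(F2)** If $\operatorname{Per}(E)<\infty$, there are uniformly bounded smooth cylinder functions $F_l\to\chi_E$ in $L^1$ with $\sup_l\int|\nabla F_l|\,dm<\infty$.

For (W), see [FH, AMMP, Hi] and [AFR, §2]. For (P), see [BS, Propositions 5.5 and 6.3, Lemma 6.11, Theorems 5.18 and 6.14].

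We also use the Euclidean theory [AFP, §§3.5 and 3.11]. Let $F$ have locally finite perimeter in $\Omega$.

- $|D\chi_F|$ is the restriction of $\mathcal S^{d-1}$ to the reduced boundary. The Lebesgue density of $F$ is $\frac12$ there, and is $0$ or $1$ at $\mathcal S^{d-1}$-a.e. other point.
- The vector $\nu_F$ is normal to any given $C^1$ hypersurface at $|D\chi_F|$-a.e. point of that hypersurface.
- The measures $D_a\chi_F$ and $|D_a\chi_F|$ are the integrals, over the lines in coordinate direction $a$, of the signed and unsigned counting measures of the jump points.

Here a *jump point* on a line is a point $s$ such that the indicator is a.e. equal to two different constants on $(s-\delta,s)$ and $(s,s+\delta)$, for some $\delta>0$.

### Lines

For each *direction* $i$ we define a map $\Psi:\mathbb R\times Z\to X$.

- In (W), $i\in\mathbb N$, $Z=\ker\hat h_i$ with its Gaussian measure, and $\Psi(s,\zeta)=\zeta+sh_i$.
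- In (P), $1\le i\le n$, $Z=\mathbb R^{n-1}\times\Upsilon$ with measure $dv\otimes\pi$, and $\Psi(s,(v,\eta))=\eta+\delta_{(s,v)}$. Here $s$ is placed in the $i$-th coordinate.

Write $E_\zeta=\{s:\Psi(s,\zeta)\in E\}$. The perturbations $z_t,y_t,s_t,\zeta_t$ are defined by the same formulas as $x_t$. The following two properties let us treat both settings together.

**(S1)** $\Phi(z,y)_t=\Phi(z_t,y_t)$, where $z_t$ is a nondegenerate Gaussian vector independent of $y_t$. The same holds for $\Psi$.

**(S2)** Preimages of null sets under $\Psi$ are null. Every coordinate line in a chart has the form $\Psi(\cdot,\zeta)$. If a property holds for a.e. $\zeta$ in each direction, then for a.e. $y$ it holds on almost every coordinate line of $\mathbb R^d\times\{y\}$.

In (W), (S2) is Fubini's theorem. In (P), it follows by iterating Mecke's formula
$$\int\sum_{p\in x}F(p,x)\,d\pi(x)=\iint F(p,\eta+\delta_p)\,dp\,d\pi(\eta).$$

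### Smooth functions and graphs

In the rest of this section and in §4, $M$ is a Wiener space or $\mathbb R^q\times\Upsilon$ with $q\ge0$. This includes all the spaces $X,Y,Z$.

In (W), a function is *smooth local* if it is a smooth function of finitely many $\hat h_i$. In (P), a function $a(v,\eta)$ is *smooth local* if:

- it depends on $\eta$ only through the restriction of $\eta$ to some compact set; and
- $a(v,\sum_{i\le k}\delta_{p_i})$ is smooth in $(v,p_1,\dots,p_k)$ for every $k$.

Put $\|a\|_{C^1}=\sup|a|+\sup|\nabla a|$. Let $C^1(M)$ consist of the sums $G=\sum a_l$ of smooth local functions with $\sum\|a_l\|_{C^1}<\infty$. Such a $G$ is continuous on $M$. Along the tangent Hilbert spaces it is Lipschitz and continuously Fréchet differentiable.

A *$C^1$ graph* is a set $\{\Psi(G(\zeta),\zeta):\zeta\in Z\}$ with $G\in C^1(Z)$. Its normal direction at $\Psi(G(\zeta),\zeta)$ is $(1,-\nabla G(\zeta))$.

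The semigroup $T_t$ on $M$ is symmetric. Its Dirichlet form is $\int|\nabla f|^2dm$, with domain $W^{1,2}$. Cylinder functions, taken compactly supported in $v$, form a core for its generator $L$; for (P) see [AKR]. Hence $W^{1,2}$ coincides with the weak Sobolev space. In particular, it contains every smooth local $a$ with $a,|\nabla a|\in L^2$. The bound (1.1) holds with $\kappa=0$; for (P) this follows from [EH] and tensorization.

The path $t\mapsto x_t$ is almost surely continuous. In (P), the growth condition and the Borel–Cantelli lemma show that only finitely many particles visit a given compact set during a bounded time interval.

The next lemma is standard. We include the proof because we need all real $t$.

**Lemma 2.1.** *If $B\subset M$ is Borel, then $t\mapsto T_t\chi_B(x)$ is continuous on $[0,\infty)$ for a.e. $x$. In particular, $\mathbb P(x_t\in B)\to1$ as $t\downarrow0$ for a.e. $x\in B$.*

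*Proof.* Choose closed sets $C_l$ and open sets $U_l$ with $C_l\subset B\subset U_l$ and $m(U_l\setminus C_l)\le2^{-l}$. Choose continuous functions with $\chi_{C_l}\le\varphi_l\le\chi_{U_l}$. Then
$$|T_t\chi_B-T_t\varphi_l|\le T_t\chi_{U_l\setminus C_l}.$$
The right side is lower semicontinuous in $t$, so its supremum can be taken over rational $t>0$. By Stein's $L^2$ maximal inequality [St], this supremum tends to $0$ a.e. as $l\to\infty$. Thus, for a.e. $x$, the function $t\mapsto T_t\chi_B(x)$ is a uniform limit of continuous functions. ∎

## 3. Proof of Theorem B

Besides the chain rule, we use two standard facts.

- If $h\in\mathcal D$, then $|\nabla h|=0$ a.e. on $\{h=0\}$.
- The bound (1.1) implies the reverse Poincaré inequality [AGS, Corollary 2.3]. In particular, for all sufficiently small $t$,
$$|\nabla T_t\varphi|\le t^{-1/2}\|\varphi\|_\infty\qquad(\varphi\in L^2\cap L^\infty).\tag{3.1}$$

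Let $\mathcal K=\{g\in\mathcal D:|\nabla g|\le\lambda\}$, and let $\overline{\mathcal K}$ be its closure in $L^2$. The set $\mathcal K$ is convex and closed in $\mathcal D$. The operator $Q_t=e^{-\kappa t}T_t$ preserves $\mathcal K$ and is bounded from $L^2$ to $\mathcal D$. Hence $Q_t\overline{\mathcal K}\subset\mathcal K$. Letting $t\downarrow0$ shows that $\overline{\mathcal K}\cap\mathcal D=\mathcal K$.

First suppose that $f\in\mathcal D$. Let $g$ be the $L^2$ projection of $f$ onto $\overline{\mathcal K}$, and put $h=f-g$. Then $\|g\|_2\le\|f\|_2$, and
$$\langle h,\phi-g\rangle\le0\qquad\text{for all }\phi\in\overline{\mathcal K}.\tag{3.2}$$

**Step 1: an energy inequality.** Taking $\phi=Q_tg$ gives
$$\langle g,(1-Q_t)g\rangle\le\langle f,(1-Q_t)g\rangle.$$
Since $1-Q_t$ is nonnegative, Cauchy–Schwarz yields $\langle g,(1-Q_t)g\rangle\le\langle f,(1-Q_t)f\rangle$. Divide both inequalities by $t$ and let $t\downarrow0$. The spectral theorem gives $g\in\mathcal D$, hence $g\in\mathcal K$, and
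$$\mathcal E(g)+\kappa\|g\|_2^2\le\mathcal E(f)+\kappa\|f\|_2^2,\qquad
\mathcal E(h,g)+\kappa\langle h,g\rangle\ge0.\tag{3.3}$$

**Step 2: $|\nabla g|=\lambda$ a.e. on $\{h\ne0\}$.** Let $0<\delta\le\lambda/2$. Let $A$ be any set of finite measure on which $|\nabla g|^2\le\lambda^2-2\lambda\delta$, and put $v_t=T_t\chi_A$. By (1.1),
$$|\nabla Q_tg|^2\le T_t|\nabla g|^2\le\lambda^2-2\lambda\delta v_t\le(\lambda-\delta v_t)^2.$$
By (3.1), the gradient of $\frac12\delta\sqrt t\,v_t^2$ has norm at most $\delta v_t$ for small $t$. Therefore both functions
$$\phi_\pm=Q_tg\pm\tfrac12\delta\sqrt t\,v_t^2$$
belong to $\mathcal K$. Insert them in (3.2). Since $g,h\in\mathcal D$, we obtain
$$\tfrac12\delta\,|\langle h,v_t^2\rangle|\le t^{-1/2}\langle h,g-Q_tg\rangle=O(\sqrt t).$$
As $v_t^2\to\chi_A$ in $L^2$, it follows that $\int_Ah\,dm=0$. Since $A$ and $\delta$ are arbitrary, $h=0$ a.e. on $\{|\nabla g|<\lambda\}$.

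**Step 3: conclusion.** Let $U=\{f\ne g\}$. It has finite measure by Step 2. By locality, the second inequality in (3.3) reads
$$\int_U|\nabla g|^2dm\le\int_U\big(\Gamma(f,g)+\kappa(f-g)g\big)\,dm.$$
Using Step 2 and $(f-g)g\le f^2/4$, we get
$$\lambda^2m(U)\le\int_U\Big(\lambda|\nabla f|+\frac\kappa4f^2\Big)dm.\tag{3.4}$$
Off $U$ we have $|\nabla g|^2\le\lambda|\nabla f|$. Hence also
$$\mathcal E(g)\le\lambda\int|\nabla f|\,dm+\frac\kappa4\|f\|_2^2.\tag{3.5}$$

For general $f$, choose $f_l\in\mathcal D$ with $f_l\to f$ in $L^2$ and $\int|\nabla f_l|\,dm\to V(f)$. Their projections $g_l$ converge in $L^2$ to the projection $g$ of $f$. By (3.5), $g\in\mathcal D$, so $g\in\mathcal K$. Along a subsequence, $f_l-g_l\to f-g$ a.e. Fatou's lemma then gives $m(f\ne g)\le\liminf m(f_l\ne g_l)$, and (3.4) completes the proof. ∎

**The $L^1$ version.** Let $f\in L^1$, and define $V(f)$ using $L^1$ convergence. Take any $\kappa>0$ for which (1.1) holds. Apply Theorem B to the truncation of $f$ at $\pm2\lambda/\sqrt\kappa$. With Markov's inequality, this gives $g$ with $|\nabla g|\le\lambda$ and
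$$m(f\ne g)\le\frac{V(f)+\sqrt\kappa\,\|f\|_1}{\lambda}.$$

## 4. From Lipschitz to $C^1$

In (P), conditioning on the particles in a ball produces a function that jumps when a particle crosses the boundary. We use random thinning instead.

**Lemma 4.1.** *Let $g\in W^{1,2}(M)$ satisfy $|g|\le\lambda$ and $|\nabla g|\le\lambda$ a.e. Then $g$ is a $W^{1,2}$ limit of smooth local functions $a$ with $\|a\|_{C^1}\le3\lambda$.*

*Proof.* In (W), condition on finitely many coordinates and apply $T_\varepsilon$.

In (P), fix $\vartheta\in C_c^\infty(\mathbb R^n)$ with $\sin\vartheta=1$ on $B_1$ and $|\nabla\vartheta|\le\frac12$. For $0<\varepsilon\le1$ put $\theta(p)=\sin^2\vartheta(\varepsilon p)$. Then
$$|\nabla\theta|\le\varepsilon\sqrt{\theta(1-\theta)}.\tag{4.1}$$
From $\zeta=(v,\eta)$ construct a random point $\zeta'$ by three independent operations:

1. Keep each particle $p$ of $\eta$ independently with probability $\theta(p)$.
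2. Add a Poisson process of intensity $1-\theta$.
3. Displace $v$ and every particle by independent vectors with a fixed smooth density supported in the $\varepsilon$-ball.

This procedure preserves $m$. Hence $Sg(\zeta)=\mathbb Eg(\zeta')$ defines a contraction of $L^2$. As $\varepsilon\to0$, we have $Sg\to g$ in $L^2$ for cylinder functions by dominated convergence, and therefore for all $g\in L^2$.

If $p_1,\dots,p_k$ are the particles of $\eta$ in $\operatorname{supp}\theta$, then
$$Sg(\zeta)=\sum_{I\subset\{1,\dots,k\}}\ \prod_{i\in I}\theta(p_i)\prod_{i\notin I}(1-\theta(p_i))\ g_{|I|}\big(v,(p_i)_{i\in I}\big).\tag{4.2}$$
Here $g_r$ is a mollification of
$$(v,p_1,\dots,p_r)\mapsto\mathbb E\,g\Big(v,\omega+\sum_{i\le r}\delta_{p_i}\Big),$$
and $\omega$ is the added process after displacement. The intensity of $\omega$ is at most $1$ and equals $1$ off a compact set. So its law has bounded density with respect to $\pi$. By Mecke's formula, the last displayed function lies in $L^1_{\rm loc}$ and depends continuously on $g\in L^2$. Thus $Sg$ is smooth local, and the values and derivatives of each $g_r$ depend continuously on $g\in L^2$.

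Differentiate (4.2). The derivatives falling on the functions $g_{|I|}$ form a vector of norm at most $S|\nabla g|(\zeta)$. For cylinder functions this is Jensen's inequality. It extends to $W^{1,2}$ by density.

For the derivatives of the weights, let $b_i$ be the indicator that $p_i$ is kept. When $0<\theta(p_i)<1$, put
$$e_i=\frac{b_i-\theta(p_i)}{\sqrt{\theta(p_i)(1-\theta(p_i))}}.$$
By (4.1), the contribution of particle $i$ has norm at most $\varepsilon|\mathbb E[e_i\,g(\zeta')]|$. It vanishes when $\theta(p_i)\in\{0,1\}$. The $e_i$ are orthonormal, so Bessel's inequality gives, at every point,
$$|\nabla Sg|\le S|\nabla g|+\varepsilon\,(S(g^2))^{1/2}.$$
Hence $\|Sg\|_{C^1}\le3\lambda$ and $\limsup_{\varepsilon\to0}\|\nabla Sg\|_2\le\|\nabla g\|_2$. The latter bound and $L^2$ convergence imply $W^{1,2}$ convergence. ∎

**Proposition 4.2.** *Let $u\in L^2(M)$ with $V(u)<\infty$, and let $\varepsilon>0$. There is $G\in C^1(M)$ with $m(u\ne G)<\varepsilon$ such that, for a.e. $\zeta$,*
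$$\frac{G(\zeta_t)-G(\zeta)}{\sqrt{2t}}\longrightarrow\langle\nabla G(\zeta),\xi\rangle\quad\text{in probability as }t\downarrow0.\tag{4.3}$$

*Proof.* For $f\in W^{1,2}$, let $f^\lambda$ be the projection from §3, truncated at $\pm\lambda$. Then $|f^\lambda|\le\lambda$ and $|\nabla f^\lambda|\le\lambda$. By (3.3), (3.4), Cauchy–Schwarz and Chebyshev's inequality,
$$\|f^\lambda\|_{W^{1,2}}\le\|f\|_{W^{1,2}},\qquad m(f\ne f^\lambda)\le\lambda^{-2}\|f\|_{W^{1,2}}^2.$$

By Theorem B and truncation, choose a bounded $g_1\in W^{1,2}$ with bounded gradient and $m(u\ne g_1)<\varepsilon/2$. Given $g_l$, use Lemma 4.1 to choose $a_l$ with
$$\|g_l-a_l\|^2_{W^{1,2}}\le\varepsilon\,8^{-l-1},$$
and set $g_{l+1}=(g_l-a_l)^{\lambda}$ with $\lambda=2^{-l-1}$. Then
$$\sum_l\big(\|a_l\|_{C^1}+\|a_l\|_{W^{1,2}}\big)<\infty,\qquad m(g_{l+1}\ne g_l-a_l)\le\varepsilon\,2^{-l-1}.$$
Outside a set of measure less than $\varepsilon$, we have $u=a_1+\dots+a_l+g_{l+1}$ for all $l$. Hence $u$ equals $G=\sum a_l$ there.

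Let $\Delta_t(G)$ be the difference of the two sides of (4.3). For smooth local $a$, Taylor's formula gives $\Delta_t(a)\to0$ almost surely, at every $\zeta$. It remains to control the tails $R_N=\sum_{l>N}a_l$.

The Gaussian Poincaré inequality in the variable $\xi$ gives
$$\operatorname{Var}R_N(\zeta_t)\le2t\sup|\nabla R_N|^2.$$
Put $\Lambda_N^2=\int_0^\infty|LT_sR_N|^2ds$. By the spectral theorem, $\int\Lambda_N^2dm=\frac12\mathcal E(R_N)\to0$. For a.e. $\zeta$, Cauchy–Schwarz gives
$$|T_tR_N(\zeta)-R_N(\zeta)|\le\sqrt t\,\Lambda_N(\zeta)$$
for rational $t$. By continuity it holds for all $t$. Therefore
$$\sup_{t>0}\mathbb E|\Delta_t(R_N)|\le2\sup|\nabla R_N|+\Lambda_N(\zeta).$$
The right side has lower limit $0$ as $N\to\infty$, for a.e. $\zeta$. This proves (4.3). ∎

## 5. Rectifiability and blow-up

We say that $E$ *blows up at $x$ with normal $\mathbf n$* if $|\mathbf n|=1$ and $\chi_E(x_t)\to\mathbf 1_{\{\langle\mathbf n,\xi\rangle>0\}}$ in probability. Such a vector $\mathbf n$ is unique.

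**Lemma 5.1.** *Let $\operatorname{Per}(E)<\infty$ and fix a direction. There is a countable family $\mathscr G\subset C^1(Z)$ with the following property. For a.e. $\zeta$ and every jump point $s$ of $E_\zeta$, there is $G\in\mathscr G$ such that $s=G(\zeta)$ and $E$ blows up at $\Psi(s,\zeta)$ with normal*
$$\pm\frac{(1,-\nabla G(\zeta))}{\sqrt{1+|\nabla G(\zeta)|^2}}.$$
*The sign is that of the jump.*

*Proof.* By passing to the complement, it suffices to treat upward jumps. Fix rationals $a<b$ and put
$$u(\zeta)=b-\int_a^b\chi_E(\Psi(s,\zeta))\,ds.$$
Define $u_l$ by the same formula with the functions $F_l$ from (F2). Then
$$|\nabla u_l|\le\int_a^b|\nabla F_l|(\Psi(s,\cdot))\,ds.$$

In (W), the Gaussian density is bounded below on $[a,b]$. It follows that $V(u)<\infty$.

In (P), take a cutoff $\psi(v,\eta)=\alpha(v)\,\beta(\int\varphi\,d\eta)$. Here $\alpha,\beta,\varphi$ are smooth, nonnegative and compactly supported, and $\varphi=1$ on $D=[a,b]\times\operatorname{supp}\alpha$. The number $\eta(D)$ is bounded where $\psi\ne0$. Mecke's formula therefore gives
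$$\int_Z\psi(\zeta)\int_a^bF(\Psi(s,\zeta))\,ds\,dm(\zeta)\le C_\psi\int F\,d\pi\qquad(F\ge0).$$
Also $|\nabla\psi|\in L^1\cap L^2$, and the $u_l$ are uniformly bounded. Hence $\psi u_l\to\psi u$ in $L^2$ with gradients bounded in $L^1$, so $V(\psi u)<\infty$. Countably many sets of the form $\{\psi=1\}$ cover $Z$.

In both cases, Proposition 4.2 shows that almost all of $Z$ is covered by countably many sets $\{u=G\}$, where $G\in C^1(Z)$ satisfies (4.3). For each such $G$, let $A$ be the Borel set of those $\zeta$ for which
$$a<G(\zeta)<b\quad\text{and}\quad E_\zeta\cap(a,b)=(G(\zeta),b)\ \text{ up to a null set}.$$
As $a,b,G$ vary, these countably many sets account for all upward jumps on almost every line.

For a.e. $\zeta\in A$, both (4.3) and $\mathbb P(\zeta_t\in A)\to1$ hold, the latter by Lemma 2.1. Fix such a $\zeta$, and put $s=G(\zeta)$ and $x=\Psi(s,\zeta)$. By (S1), with probability tending to $1$,
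$$\chi_E(x_t)=\mathbf 1_{\{s_t>G(\zeta_t)\}}.$$
By (4.3), $(s_t-G(\zeta_t))/\sqrt{2t}$ converges in probability to $\langle(1,-\nabla G(\zeta)),\xi\rangle$. This limit is almost surely nonzero, which proves the blow-up. ∎

**Proposition 5.2.** *If $\operatorname{Per}(E)<\infty$, then $\|E\|$-a.e. point $x$ lies on one of the graphs of Lemma 5.1, the vector $\nu_E(x)$ is normal to that graph, and $E$ blows up at $x$ with normal $\nu_E(x)$.*

*Proof.* Fix a chart of level $j$. For a.e. $y\in Y_0$, the set $F=E_y$ has locally finite perimeter in $\Omega$, and $|D\chi_F|\le\sum_a|D_a\chi_F|$. By slicing and (S2), $|D\chi_F|$-a.e. $z$ is a jump point, in some coordinate direction $a$, of a line to which Lemma 5.1 applies. The sign of that jump is the sign of $(\nu_F)_a(z)$.

Thus $x=\Phi(z,y)$ lies on one of the graphs, and $E$ blows up at $x$ with a vector $\mathbf n(x)$ normal to that graph. By (F1), this holds $\|E\|$-a.e.

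It remains to identify $\mathbf n$. For fixed $y$, the equation $s=G(\zeta)$ of the graph defines one of countably many $C^1$ hypersurfaces in $\mathbb R^d$. The vector $\Pi_j\mathbf n(x)$ is normal to this hypersurface at $z$, and its $a$-th component has the sign of the jump. Hence
$$\nu_F(z)=\frac{\Pi_j\mathbf n(x)}{|\Pi_j\mathbf n(x)|}\qquad\text{for }|D\chi_F|\text{-a.e. }z.$$
By (F1), $\Pi_j\mathbf n$ is a positive multiple of $\Pi_j\nu_E$ at $\|E\|$-a.e. point where $\Pi_j\nu_E\ne0$. Letting $j\to\infty$ gives $\mathbf n=\nu_E$. ∎

## 6. The rest of the essential boundary is negligible

We now show that Lebesgue density $0$ in a section implies semigroup density $0$, outside a set of codimension-one measure zero. We need a majorant of the maximal function that is monotone and Lipschitz as a function of the set. The construction uses Rota's martingale representation of the semigroup (see [St]).

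**Lemma 6.1.** *Let $0<\lambda<1$. To each Borel set $B\subset Y$ one can assign a function $R_B\ge0$ on $Y$, with $R_\emptyset=0$, such that:*

1. *For a.e. $y$, $\ \sup_{0<t\le1}T_t\chi_B(y)\le\lambda+R_B(y)$.*
2. *If $B\subset B'$, then $R_B\le R_{B'}$ a.e. and $\int(R_{B'}-R_B)\,dm\le m(B'\setminus B)/\lambda$.*

*Proof.* Let $(\mathsf Y_s)_{0\le s\le1}$ be the stationary process with semigroup $T_s$. It consists of independent Brownian particles in (P), and is the Ornstein–Uhlenbeck process in (W). Use the augmented filtration generated by $\mathsf Y_0$ and the countably many independent driving Brownian motions. By martingale representation,
$$N^B_s=\mathbb P(\mathsf Y_1\in B\mid\mathcal F_s)=T_{1-s}\chi_B(\mathsf Y_s)$$
has a continuous version. Define
$$\mathcal A_B=\Big\{\max_{0\le s\le1}N_s^B\ge\lambda\Big\},\qquad R_B(\mathsf Y_1)=\mathbb P(\mathcal A_B\mid\mathsf Y_1).$$

By the symmetry of $T_t$, for rational $t\le1$ we have almost surely
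$$T_{2t}\chi_B(\mathsf Y_1)=\mathbb E[N^B_{1-t}\mid\mathsf Y_1]\le\lambda+R_B(\mathsf Y_1).$$
Lemma 2.1 extends this to all $t\le1$, which proves assertion 1.

Stop $N^B$ when it first reaches $[\lambda,1]$. On $\{N_0^B<\lambda\}$, the stopped martingale ends at $\lambda$ if $\mathcal A_B$ occurs. Otherwise it ends at $0$, because $N_1^B\in\{0,1\}$. Optional stopping gives the exact formula
$$\int R_B\,dm=\mathbb P(\mathcal A_B)=\mathbb E\min(1,N_0^B/\lambda).$$
If $B\subset B'$, then $\mathcal A_B\subset\mathcal A_{B'}$ almost surely, and $\mathbb E(N_0^{B'}-N_0^B)=m(B'\setminus B)$. Assertion 2 follows. ∎

**Proposition 6.2.** *Let $\operatorname{Per}(E)<\infty$ and fix a chart. For a.e. $y\in Y_0$, and for $\mathcal S^{d-1}$-a.e. $z\in\Omega$ at which $E_y$ has Lebesgue density $0$, we have $T_t\chi_E(\Phi(z,y))\to0$ as $t\downarrow0$.*

*Proof.* By exhaustion, we may replace $\Omega$ by a bounded open subset and $Y_0$ by a Borel subset $Y_1$ on which $|D\chi_{E_y}|(\Omega)$ is bounded. Fix $0<\lambda<1$. All cubes below are half-open dyadic cubes. We write $\ell(Q)$ for the side of $Q$ and $\hat Q$ for its parent. Constants $C$ may depend on $d$ and $\Omega$.

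**Step 1: a covering of small total size.** Put $\tau=\frac14\min(1,|B_1|)$, where $B_1\subset\mathbb R^d$. Call $Q$ *$y$-light* if
$$y\in Y_1,\qquad\overline Q\subset\Omega,\qquad|E_y\cap3Q|\le\tau|Q|.$$
Let $O_{l,y}$ be the union of the $y$-light cubes of side at most $2^{-l}$. These sets decrease in $l$. Their intersection contains no point where $E_y$ has Lebesgue density $\frac12$. Hence $|D\chi_{E_y}|(O_{l,y})\to0$.

Among the subcubes $Q$ of these light cubes, consider those with
$$2^{-d-1}<\frac{|E_y\cap Q|}{|Q|}\le\frac12,$$
and let $\mathcal Q_{l,y}$ be the family of maximal ones. They are disjoint.

They also cover almost all of $E_y\cap O_{l,y}$. Indeed, descend from a light cube towards a point of Lebesgue density $1$. The parent of the first cube in which $E_y$ has proportion greater than $\frac12$ satisfies the displayed condition.

The relative isoperimetric inequality gives $\ell(Q)^{d-1}\le C|D\chi_{E_y}|(Q)$ for $Q\in\mathcal Q_{l,y}$. For fixed $l$, define the Borel sets
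$$A_Q=\{y\in Y_1:Q\in\mathcal Q_{l,y}\},\qquad \mathcal U=\bigcup_QQ\times A_Q.$$
By dominated convergence,
$$\varepsilon_l:=\sum_Q\ell(Q)^{d-1}m(A_Q)\le C\int_{Y_1}|D\chi_{E_y}|(O_{l,y})\,dm(y)\longrightarrow0.\tag{6.1}$$

**Step 2: reduction to the covering.** By Lemma 2.1, a.e. $y\in Y_1$ has the following property: each $y$-light cube is $y_t$-light with probability tending to $1$.

Fix such a $y$, and let $z\in\Omega$ be a point of Lebesgue density $0$ of $E_y$. In a sufficiently fine generation, all the finitely many cubes whose closures contain $z$ are $y$-light. Their union is a neighbourhood of $z$. Hence $\mathbb P(z_t\in O_{l,y_t})\to1$. By Step 1 and (S1),
$$\limsup_{t\downarrow0}T_t\chi_E(\Phi(z,y))\le\sup_{0<t\le1}\mathbb P\big((z_t,y_t)\in\mathcal U\big).\tag{6.2}$$

**Step 3: a maximal estimate.** Put
$$B_Q=\bigcup_{Q'\supseteq Q}A_{Q'},\qquad r_Q=R_{B_Q}-R_{B_{\hat Q}}.$$
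By Lemma 6.1, $r_Q\ge0$ and $\int r_Q\,dm\le m(A_Q)/\lambda$. In particular, $r_Q=0$ a.e. unless $Q\subset\Omega$ and $\ell(Q)\le2^{-l}$.

For each $z'$, the section $\{y':(z',y')\in\mathcal U\}$ is the increasing union of the sets $B_Q$ with $Q\ni z'$. Use Lemma 6.1 for the countably many sets $B_Q$, and telescope. For a.e. $y$, all $z'$ and all $t\le1$, we get
$$\mathbb P\big((z',y_t)\in\mathcal U\big)\le\lambda+\sum_Qr_Q(y)\chi_Q(z').$$

For $z,z'\in\Omega$ and $t\le1$, the Gaussian density of $z_t$ at $z'$ is at most $C|z-z'|^{-d}$. Integrating against the law of $z_t$ therefore gives
$$\sup_{0<t\le1}\mathbb P\big((z_t,y_t)\in\mathcal U\big)\le\lambda+C\sum_Qr_Q(y)\Big(1+\frac{\operatorname{dist}(z,Q)}{\ell(Q)}\Big)^{-d}.\tag{6.3}$$

**Step 4: Frostman's lemma.** Put $W_l(y)=\sum_Qr_Q(y)\ell(Q)^{d-1}$. By (6.1), $\int W_l\,dm\le\varepsilon_l/\lambda\to0$. So, for a.e. $y\in Y_1$, we have $\liminf_lW_l(y)=0$, and (6.2) and (6.3) hold for every $l$. Fix such a $y$.

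Let $S$ be the set of points $z\in\Omega$ of Lebesgue density $0$ at which the left side of (6.2) exceeds $2\lambda$. It is Borel, because $T_t\chi_E(\Phi(z,y))$ is continuous in $z$ for each $t>0$.

Suppose that $\mathcal S^{d-1}(S)>0$. Frostman's lemma [Ma, Theorem 8.8] gives a nonzero measure $\mu$ on $S$ with $\mu(B)\le r^{d-1}$ for every ball $B$ of radius $r$. (For $d=1$, take a Dirac mass.) Summing over dyadic annuli,
$$\int\Big(1+\frac{\operatorname{dist}(z,Q)}{\ell(Q)}\Big)^{-d}d\mu(z)\le C\sum_{i\ge0}2^{-id}\big(2^i\ell(Q)\big)^{d-1}\le C\ell(Q)^{d-1}.$$
Now (6.2) and (6.3) give $\lambda\mu(S)\le CW_l(y)$ for every $l$, a contradiction.

Thus $\mathcal S^{d-1}(S)=0$. Letting $\lambda\downarrow0$ along a sequence completes the proof. ∎

**Proof of Theorem A when $\operatorname{Per}(E)<\infty$.** Fix a chart. Apply Proposition 6.2 to $E$ and to its complement. For a.e. $y\in Y_0$, it shows that $(\partial_*E)_y\cap\Omega$ is contained in the reduced boundary of $E_y$, up to an $\mathcal S^{d-1}$-null set.

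Proposition 5.2 gives the reverse inclusion, because a half-space blow-up has density $\frac12$. Hence
$$\mathcal S^{d-1}\llcorner(\partial_*E)_y=|D\chi_{E_y}|\quad\text{in }\Omega.$$
It follows that $\rho_j\llcorner\partial_*E=\|E\|_j$ for every $j$. Letting $j\to\infty$ proves (b), and also (a) in this case. Parts (c) and (d) now follow from (b) and Proposition 5.2. ∎

## 7. Federer's criterion

It remains to prove that $\rho(\partial_*E)<\infty$ implies $\operatorname{Per}(E)<\infty$. As in Federer's proof [Fe, 4.5.11], we work on lines. The symmetry of the semigroup replaces the Euclidean covering arguments.

**Lemma 7.1.** *Let $E$ be any Borel set and fix a direction. For a.e. $\zeta$, the function $\chi_{E_\zeta}$ is a.e. constant on every open interval disjoint from $(\partial_*E)_\zeta$.*

*Proof.* Put $f_t(s)=T_t\chi_E(\Psi(s,\zeta))$. By (S1), $f_t$ is continuous for $t>0$. By Lemma 2.1 and (S2), for a.e. $\zeta$ we have $f_t\to\chi_{E_\zeta}$ a.e. on $\mathbb R$.

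**Step 1.** We claim that, for a.e. $\zeta$, the following holds at every $s$:

> If $E_\zeta$ is null in a one-sided neighbourhood of $s$, then $f_t(s)$ does not tend to $1$.

We treat right neighbourhoods; left ones are symmetric. Fix a rational $q$ and define the Borel functions
$$\phi(\zeta)=\inf\{s\le q:|E_\zeta\cap(s,q)|=0\}\in[-\infty,q],\qquad b_k(\zeta)=\mathbb P\big(\phi(\zeta_{1/k})\le\phi(\zeta)\big).$$
Let $A$ be a set of finite measure on which $b_k\to0$. The joint distribution of $(\zeta,\zeta_t)$ under $m\otimes\mathbb P$ is symmetric. Therefore
$$\int_Ab_k\,dm\ge\frac12\int_AT_{1/k}\chi_A\,dm\longrightarrow\frac12m(A).$$
Dominated convergence forces $m(A)=0$. Hence $\limsup_kb_k(\zeta)>0$ for a.e. $\zeta$, simultaneously for all rational $q$.

Now suppose that $s<q$ and $|E_\zeta\cap(s,q)|=0$. Then $\phi(\zeta)\le s$, so (S1) gives
$$1-f_{1/k}(s)\ge b_k(\zeta)\,\mathbb P(s<s_{1/k}<q).$$
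The last probability tends to $\frac12$, which proves the claim. The claim also applies to the complement of $E$.

**Step 2.** Fix $\zeta$ outside the exceptional sets, and let $J$ be an open interval disjoint from $(\partial_*E)_\zeta$. On $J$, the limit $f=\lim_kf_{1/k}$ exists everywhere and takes values in $\{0,1\}$. It is of Baire class one and equals $\chi_{E_\zeta}$ a.e. By Step 1, if $f$ is constant on an open subinterval, then it takes the same value at the endpoints of that subinterval which lie in $J$.

Let $D$ be the relatively closed set of points of $J$ near which $f$ is not constant. Suppose that $D\ne\emptyset$. By Baire's theorem, $f|_D$ has a point of continuity. So there is an open interval $J'\subset J$ meeting $D$ such that $f$ equals a constant $c$ on $D\cap J'$.

The function $f$ is constant on each component of $J'\setminus D$, and each component has an endpoint in $D\cap J'$. Hence $f=c$ throughout $J'$. This contradicts $D\cap J'\ne\emptyset$. Thus $D$ is empty, and $f$ is constant on $J$. ∎

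**End of the proof of Theorem A.** Suppose that $\rho(\partial_*E)<\infty$, and fix a chart of level $j$. For a.e. $y\in Y_0$, the set $S=(\partial_*E)_y$ has locally finite $\mathcal S^{d-1}$ measure in $\Omega$.

Take an open coordinate cube $Q\Subset\Omega$ and a coordinate direction. Let $N(\hat z)$ be the number of points of $S\cap Q$ on the line with transverse coordinate $\hat z$. Eilenberg's inequality [Fe, 2.10.25] gives
$$\int^*N(\hat z)\,d\hat z\le C\,\mathcal S^{d-1}(S\cap Q)<\infty.$$
By Lemma 7.1 and (S2), on almost every such line the essential variation of $\chi_{E_y}$ in $Q$ is at most $N(\hat z)$, and all jump points lie in $S$.

By the slicing characterization of BV functions [AFP, §3.11], $E_y$ has locally finite perimeter in $\Omega$, and $|D\chi_{E_y}|$ is concentrated on $S$. De Giorgi's theorem then gives $|D\chi_{E_y}|\le\mathcal S^{d-1}\llcorner S$ in $\Omega$. Hence $\|E\|_j(X)\le\rho_j(\partial_*E)$. By (F1),
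$$\operatorname{Per}(E)\le\rho(\partial_*E)<\infty.\qquad∎$$

**Remark.** In (W), neither $\partial_*E$ nor $\|E\|$ depends on the basis. Taking the supremum over bases in (a) and (b) shows that Theorem A also holds for the coordinate-free measure $\mathscr S^{\infty-1}$ of [AF].

## 8. Fine properties of BV functions

Theorem A yields an infinite-dimensional Federer–Vol'pert theorem.

**Corollary 8.1.** *Let $f$ be a bounded Borel BV function on $X$. For $\rho$-a.e. $x$ there are numbers $f^-(x)\le f^+(x)$ and a unit vector $\nu\in H_x$ such that*
$$f(x_t)\longrightarrow f^+(x)\mathbf 1_{\{\langle\nu,\xi\rangle>0\}}+f^-(x)\mathbf 1_{\{\langle\nu,\xi\rangle<0\}}\quad\text{in probability}.$$
*In particular, $T_tf\to\frac12(f^++f^-)$ $\rho$-a.e. The jump set $\{f^-<f^+\}$ is covered, up to a $\rho$-null set, by countably many $C^1$ graphs.*

*Proof.* By the coarea formula [BS, AMMP], there is a countable dense set of levels $c$ for which $E_c=\{f>c\}$ has finite perimeter. By Theorem A, outside a single $\rho$-null set each $E_c$ has density $0$, has density $1$, or blows up to a half-space.

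At such a point $x$, let $f^-(x)$ be the supremum of the levels with density $1$, and let $f^+(x)$ be the infimum of the levels with density $0$. The levels strictly between them have half-space blow-ups. These half-spaces are nested and all have probability $\frac12$, so they have a common normal $\nu$. If $f^-(x)=f^+(x)$, take any unit vector $\nu$.

Convergence of the indicators at a dense set of levels gives the stated convergence of $f(x_t)$. Finally, the jump set is contained in $\bigcup_c\partial_*E_c$, so Theorem A(c) applies. ∎
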